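\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem{defn}{Definition}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Hn}{\mathbb H^n}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{The blow-up surface of the damped semilinear wave equation with potential and subconformal power nonlinearity}
\author{Claude}
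\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how solutions of $u_{tt}-\Delta u+D(x)u_t+V(x)u=|u|^p$ blow up, in every dimension $n\ge2$ and for every power $1<p<1+\frac4{n-1}$. This range contains the Strauss exponent. No sign, size or symmetry condition is imposed on the data or on the coefficients. We prove that the blow-up surface is $C^1$ and strictly space-like, so that it has no characteristic points. Near each of its points the solution is asymptotic to a Lorentz transform of the blow-up solution of $u''=u^p$. Such a description was known in one dimension, and in higher dimensions for special data. The proof rewrites the equation in a backward light cone as a damped Klein--Gordon equation on hyperbolic space, and rests on a one-sided \L ojasiewicz inequality near sums of solitons.
\end{abstract}

\section{Introduction and main results}

Small solutions of
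\[
u_{tt}-\Delta u=|u|^p,\qquad (t,x)\in(0,\infty)\times\R^n,
\]
change their behavior at the Strauss exponent $p_S(n)$, the positive root of $(n-1)p^2-(n+1)p-2=0$. Blow-up for $p<p_S(n)$ is due to John \cite{John}, Glassey \cite{Glassey} and Sideris \cite{Sideris}. The critical case is due to Schaeffer \cite{Schaeffer}, Yordanov and Zhang \cite{YZ} and Zhou \cite{Zhou}. For global existence above $p_S(n)$ see Georgiev, Lindblad and Sogge \cite{GLS} and Tataru \cite{Tataru}.

The blow-up results persist in the presence of a scattering damping $D(x)u_t$ and a short range potential $V(x)u$. Lai, Liu, Tu and Wang \cite{LLTW} treated subcritical powers, and the critical power when $V=0$. Ikeda, Tu and Wang \cite{ITW} proved blow-up at $p=p_S(n)$ for nonnegative, measurable, non-radial $D$ and $V$. A global existence result for large scattering damping in three dimensions was obtained by Adamson, Metcalfe and Wang \cite{AMW}.

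All these blow-up proofs are indirect. They bound the lifespan, but they do not say what the solution does when it ceases to exist. By finite propagation speed, the solution lives in a region $\{t<T(x)\}$ with $T$ a $1$-Lipschitz function. The graph of $T$ is the \emph{blow-up surface}. A point $X$ is \emph{characteristic} if there is no $c<1$ such that $T(x)\ge T(X)-c|x-X|$ near $X$. One wants to know how regular $T$ is, whether characteristic points occur, and what the solution looks like near the surface. With
\[
a=\frac2{p-1},\qquad \kappa=\bigl(a(a+1)\bigr)^{a/2},
\]
the natural models are the solution $\kappa(-t)^{-a}$ of $u''=u^p$ and its Lorentz transforms
\[
U_d(t,x)=\kappa\,(1-|d|^2)^{a/2}\,(d\cdot x-t)^{-a},\qquad |d|<1,\quad t<d\cdot x.
\]

Caffarelli and Friedman \cite{CF85,CF86} showed that $T$ is $C^1$ and space-like, with these local models, for $n\le3$ and for data satisfying strong positivity and monotonicity conditions. The theory for general data was developed by Merle and Zaag, for the nonlinearity $|u|^{p-1}u$. They found the blow-up rate for subconformal powers in all dimensions \cite{MZ03,MZ05}; see Hamza and Zaag \cite{HZ} for lower order terms. In one dimension they obtained the profile, the regularity of $T$ and a classification of characteristic points \cite{MZ07,MZ08,MZ12}. Such points can occur there, but not where the solution keeps one sign. In higher dimensions the profile and the regularity of $T$ are known for radial solutions away from the origin \cite{MZ11}, and for solutions which are already close to some $U_d$ \cite{MZ15,MZ16}. The stability of the ODE solution has also been studied by Donninger and Sch\"orkhuber \cite{DS}. To our knowledge, no such description was available for general data in any dimension $n\ge2$.

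Two difficulties stand in the way. One must know all self-similar profiles. One must also control the solution at a possibly characteristic point, where it may split into several solitons, and for $n\ge2$ these are not ordered along a line. Moreover, there is no comparison principle when $n\ge4$ or when lower order terms are present.

The purpose of this paper is to give the full description for the problem
\begin{equation}\label{eq:PDE}
\begin{cases}
u_{tt}-\Delta u+D(x)u_t+V(x)u=|u|^p,& t>0,\ x\in\R^n,\\
u(0,x)=f(x),\quad u_t(0,x)=g(x),
\end{cases}
\end{equation}
with real data and coefficients, under the assumptions
\begin{equation}\label{eq:ass}
n\ge2,\qquad 1<p<1+\frac4{n-1},\qquad D,V\in L^\infty_\loc,\qquad (f,g)\in H^1_\loc\times L^2_\loc.
\end{equation}
For the sake of the local existence theory, and only for it, we assume:
\begin{equation}\label{eq:extra}
\text{if } n\ge6 \text{ and } p>\tfrac{n+1}{n-2},\text{ then } D,V\in W^{1,\infty}_\loc \text{ and } (f,g)\in H^{3/2}_\loc\times H^{1/2}_\loc.
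\end{equation}
The upper bound on $p$ in \eqref{eq:ass} says that
\[
\alpha:=2a-(n-1)>0.
\]

We foliate a backward light cone by hyperboloids, as Tataru \cite{Tataru} did for the forward cone. The equation becomes a Klein--Gordon equation on hyperbolic space with constant damping $\alpha$. Its energy is the counterpart of the Lyapunov functional of Antonini and Merle \cite{AM}, and our a priori bound follows the scheme of \cite{MZ03}. Because the nonlinearity is $|u|^p$, stationary solutions are positive even if $u$ is not, and so they can be classified following Mancini and Sandeep \cite{MS}. Positive solitons attract each other. We express this by a one-sided \L ojasiewicz inequality, valid near sums of any number of solitons in any configuration, and combine it with the functional of Haraux and Jendoubi \cite{HJ}. That attraction rules out multi-solitons is known for parabolic equations \cite{CDE,BJP} and for one-dimensional wave equations \cite{MZ12,CMY}. Finally, by working at an earliest bad point of the surface, we never have to assume that a point is non-characteristic.

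\begin{defn}\label{def:sol}
For $P=(t_P,x_P)$ with $t_P>0$, let $K(P)=\{(t,x):0\le t<t_P-|x-x_P|\}$. A \emph{solution in $K(P)$} is a function $u\in H^1_\loc(K(P))\cap L^{2p}_\loc(K(P))$ which satisfies \eqref{eq:PDE} in the sense of distributions and takes the data on the base of the cone. Since $\Box u=u_{tt}-\Delta u\in L^2_\loc$, the pair $(u,u_t)$ is locally continuous in $t$ with values in $H^1\times L^2$. In the case described in \eqref{eq:extra} we require this with values in $H^{3/2}\times H^{1/2}$.

The \emph{maximal domain} $\Omega$ is the union of all cones which carry a solution. By Appendix \ref{sec:app} these solutions fit together, and $\Omega=\{0\le t<T(x)\}$, where either $T\equiv\infty$ or $T$ is positive and $1$-Lipschitz. In the second case $\Gamma$ denotes the graph of $T$, and we put
\[
u_{X,\la}(t,x)=\la^a\,u\bigl(T(X)+\la t,\ X+\la x\bigr).
\]
\end{defn}

Our results are the following.

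\begin{thm}[Blow-up surface and profile]\label{thm:main}
Assume \eqref{eq:ass} and \eqref{eq:extra}, and suppose that $T\not\equiv\infty$.

(i) The function $T$ is $C^1$, its gradient is locally H\"older continuous, and $|\nabla T(x)|<1$ for all $x\in\R^n$. In particular there are no characteristic points.

(ii) Let $\Lambda>1$. For $X$ in a compact set there are $C,\mu,\la_0>0$ such that, with $d=\nabla T(X)$,
\begin{equation}\label{eq:profile}
\|u_{X,\la}-U_d\|_{H^1(\{|x|<\Lambda,\ \Lambda^{-1}<d\cdot x-t<\Lambda\})}\le C\la^\mu,\qquad 0<\la<\la_0.
\end{equation}
\end{thm}

\begin{thm}[Pointwise asymptotics]\label{thm:point}
Let in addition $n\in\{2,3\}$ and $(f,g)\in H^2_\loc\times H^1_\loc$. For $x$ in a compact set there is $\mu>0$ such that, uniformly as $t\uparrow T(x)$,
\[
u(t,x)=\frac{\kappa\,(1-|\nabla T(x)|^2)^{1/(p-1)}}{(T(x)-t)^{2/(p-1)}}\Bigl(1+O\bigl((T(x)-t)^\mu\bigr)\Bigr).
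\]
\end{thm}

Since $p_S(n)<1+\frac4{n-1}$, these theorems identify the singularity whose existence is proved in \cite{ITW}.

\begin{cor}[Critical power]\label{cor:crit}
Let $p=p_S(n)$, and let $0\le D\le\mu_1(1+|x|)^{-\beta}$, $0\le V\le\mu_2(1+|x|)^{-\gamma}$ with $\beta>1$, $\gamma>2$. Let $(f,g)=\eps(f_0,g_0)$, where $\eps>0$ and $(f_0,g_0)\in H^1\times L^2$ is nonnegative, nonzero and compactly supported. If $n\ge10$, assume also the regularity in \eqref{eq:extra}. Then Theorem \ref{thm:main} applies, $T$ attains its minimum $T_\eps$, and $T_\eps\le\exp(C\eps^{-p(p-1)})$ for small $\eps$. At every minimum point $X$,
\[
(T_\eps-t)^{\frac2{p-1}}\,u\bigl(t,X+(T_\eps-t)\,\cdot\,\bigr)\longrightarrow\kappa\quad\text{in }L^2(B_1)\text{ as }t\uparrow T_\eps.
\]
\end{cor}

\begin{rem}
By \eqref{eq:profile}, the layer at distance about $\la$ below an open piece of $\Gamma$ contributes at least $c\la^{-a-1}$ to $\iint|u|^p$. Hence $u$ cannot be continued across any point of $\Gamma$, even as a distributional solution in $L^p_\loc$.
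\end{rem}

\begin{rem}
Theorem \ref{thm:main} is false for $|u|^{p-1}u$; see \cite{MZ12,MZ18}. It does apply to nonnegative solutions of that equation, for instance when $n\le3$, $D=V=0$, $f=0$ and $g\ge0$. Some upper bound on $p$ is necessary, since other self-similar profiles exist for $p=2$, $n\ge7$ \cite{CGS}. We make no claim for $p\ge1+\frac4{n-1}$.
\end{rem}

Section 2 deals with the elliptic problem on hyperbolic space. Section 3 proves boundedness and convergence of the solution in similarity variables. Section 4 contains the proofs of the main results. The local theory is in the appendix.

\section{Stationary solutions $Q_z$ and their interaction}

Let $\Hn=\{y=(y_0,y'):y_0=\sqrt{1+|y'|^2}\}$ be hyperbolic space, with origin $o=(1,0)$ and
\[
[y,z]=y_0z_0-y'\cdot z'=\cosh\dist(y,z).
\]
We write $r=\dist(y,o)$. For functions of $y$, gradients, integrals and Sobolev spaces are those of $\Hn$. The $L^2$ norm is $\|\cdot\|$, and $\langle\cdot,\cdot\rangle$ is the $L^2$ pairing.

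In the cone $\{|x|<-t\}$ we use the coordinates $(t,x)=e^{-s}(-y_0,y')$. Then $\Box=e^{2s}(\partial_s^2-(n-1)\partial_s-\Delta_{\Hn})$, and therefore
\begin{equation}\label{eq:conj}
\Box(e^{as}W)=e^{(a+2)s}\,(W_{ss}+\alpha W_s+LW),\qquad L=-\Delta_{\Hn}+\ell,\quad \ell=a(a-n+1).
\end{equation}
Since $-\Delta_{\Hn}\ge(n-1)^2/4$, we have $L\ge\alpha^2/4>0$. So $\|W\|_1^2=\langle LW,W\rangle$ and $\|A\|_{-1}^2=\langle A,L^{-1}A\rangle$ define equivalent norms on $H^1$ and $H^{-1}$. Put
\[
F(W)=|W|^p,\qquad G(W)=\frac{|W|^pW}{p+1},\qquad J(W)=\frac12\|W\|_1^2-\int G(W),
\]
so that $J'(W)=LW-F(W)$. The power $p+1$ is subcritical for the Sobolev embedding of $H^1$.

Let $\xi=y'/y_0\in B_1$ and $N=2a+2$. Computing $\Box\bigl((-t)^{-a}w(-x/t)\bigr)$ directly and by \eqref{eq:conj}, we get
\begin{equation}\label{eq:ball}
L\bigl(y_0^{-a}w(\xi)\bigr)=y_0^{-a-2}\bigl(a(a+1)w-\cA w\bigr),\qquad
\cA=\sum_{i,j}(\delta_{ij}-\xi_i\xi_j)\partial_i\partial_j-N\xi\cdot\nabla_\xi.
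\end{equation}
Taking $w=\kappa$ and applying isometries, we see that
\[
Q_z(y)=\kappa\,[y,z]^{-a},\qquad z\in\Hn,
\]
solves $LQ_z=Q_z^p$. It belongs to $H^1$ because $2a>n-1$. We write $Q=Q_o$ and $J_0=J(Q)>0$. Note that
\begin{equation}\label{eq:QU}
e^{as}Q_z(y)=U_d(t,x)\qquad\text{for}\quad z=(1,-d)/\sqrt{1-|d|^2}.
\end{equation}

\subsection{Classification and nondegeneracy of $Q_z$}

The next lemma is essentially contained in \cite{MS}, where uniqueness is proved with a restriction on the parameters if $n=2$. We use only the symmetry theorem of that paper and conclude by Obata's identity \cite{Obata}.

\begin{lem}\label{lem:class}
If $W\in H^1$ and $J'(W)=0$, then $W=0$ or $W=Q_z$ for some $z$.
\end{lem}

\begin{proof}
Testing with $W_-=\max(-W,0)$ gives $-\|W_-\|_1^2=\int|W|^pW_-\ge0$, so $W\ge0$. Suppose that $W\ne0$. Then $W$ is smooth and positive. By \cite[Theorem 2.1]{MS}, a positive $H^1(\Hn)$ solution of $-\Delta_{\Hn}W-\la W=W^p$, with $\la<(n-1)^2/4$ and $p$ Sobolev subcritical, is radial about some point. We may assume that this point is $o$.

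A radial $H^1$ function is $O(e^{-(n-1)r/2})$. Hence the coefficients of
\[
W_{rr}+(n-1)\coth r\,W_r-(\ell-W^{p-1})W=0
\]
converge exponentially as $r\to\infty$. The characteristic roots are $-a$ and $a-n+1$, and the second is incompatible with $W\in L^2$. By Levinson's theorem, $w=y_0^aW$ has a finite positive limit.

Put $\tanh r=\sin\vartheta$, $m=N-n>1$ and $\omega=\sin^{n-1}\vartheta\cos^m\vartheta$, and let primes denote $d/d\vartheta$. By \eqref{eq:ball},
\[
\cA w=\omega^{-1}(\omega w')'=a(a+1)w-w^p,\qquad 0<\vartheta<\pi/2.
\]
So $\omega w'$ has a limit at $\pi/2$. This limit is $0$, because $w$ is bounded and $m>1$. It follows that $w'=O(\cos\vartheta)$ and $w''=O(1)$.

Let $v=w^{-1/a}$ and $\Pi=\cA v+Nv$. The equation becomes
\begin{equation}\label{eq:Pi}
v\Pi=\frac N2\,(v'^2+v^2)+\frac1a.
\end{equation}
In particular $\Pi'=v'(Nv''-\cA v)/v$ is bounded. Set $e_1=v''$, $e_2=v'\cot\vartheta$, $e_3=-v'\tan\vartheta$ and $H^2=e_1^2+(n-1)e_2^2+me_3^2$. Then
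\[
\cA v=e_1+(n-1)e_2+me_3,\qquad \tfrac12\cA(v'^2)=H^2+v'(\cA v)'+(N-1)v'^2.
\]
Applying $\cA$ to \eqref{eq:Pi} gives $v\cA\Pi+(2-N)v'\Pi'=NH^2-(\cA v)^2$, that is,
\[
(\omega v^{2-N}\Pi')'=\omega v^{1-N}\bigl(NH^2-(\cA v)^2\bigr).
\]
The left side has integral zero over $(0,\pi/2)$. Since $1+(n-1)+m=N$, the right side is nonnegative by the Cauchy--Schwarz inequality, and it vanishes only where $e_1=e_2=e_3$. Thus $e_2=e_3$, so $v'=0$ and $w=\kappa$.
\end{proof}

The following computation of the kernel corresponds to the spectral analysis in \cite{MZ16}.

\begin{lem}\label{lem:ker}
If $\psi\in H^1$ and $L\psi=pQ^{p-1}\psi$, then $\psi$ is tangent at $Q$ to the family $\{Q_z\}$. That is, $\psi$ is a linear combination of the functions $y_0^{-a}\xi_i$, $1\le i\le n$.
\end{lem}

\begin{proof}
The operator $-\cA$ multiplies a monomial of degree $j$ by $j(j+N-1)$, modulo terms of lower degree. Hence the polynomials are spanned by polynomial eigenfunctions, and those of degree one are the linear combinations of the $\xi_i$. If $w$ is an eigenfunction of degree $j$, then $\Psi=y_0^{-a}w\in H^1$ and, by \eqref{eq:ball},
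\[
L\Psi=\bigl(a(a+1)+j(j+N-1)\bigr)y_0^{-2}\Psi.
\]
On the other hand, $pQ^{p-1}=(a(a+1)+N)y_0^{-2}$. By the symmetry of $L$, eigenfunctions of different degrees are orthogonal in $L^2(y_0^{-2a-2}dy)$, and $y_0^a\psi$ is orthogonal in this space to those of degree $j\ne1$. The measure is finite and $|\xi|<1$, so polynomials in $\xi$ are dense. The claim follows.
\end{proof}

\subsection{The energy near a sum of solitons}

\begin{lem}\label{lem:inter}
Fix $k\ge2$. Let $\Sigma=\sum_{i=1}^kQ_{z^i}$ and $\varrho=\min_{i\ne l}\dist(z^i,z^l)$. As $\varrho\to\infty$, we have $J(\Sigma)\to kJ_0$, eventually $J(\Sigma)<kJ_0$, and
\[
\|J'(\Sigma)\|_{-1}^2=o\bigl(kJ_0-J(\Sigma)\bigr).
\]
\end{lem}

\begin{proof}
Write $Q_i=Q_{z^i}$, $Q_*=\max_iQ_i$, $b=\Sigma-Q_*\le kQ_*$ and $I=\int Q_*^pb$. Then $\sup b\to0$ and $I\le\sum_{i\ne l}\int Q_i^pQ_l\to0$. Integrating over the unit ball around one point of a closest pair gives $I\ge ce^{-a\varrho}$. From $LQ_i=Q_i^p$,
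\[
J(\Sigma)-kJ_0=\frac12\int\sum_{i\ne l}Q_i^pQ_l-\frac1{p+1}\int\Bigl(\Sigma^{p+1}-\sum_iQ_i^{p+1}\Bigr).
\]
Both integrals are $O(I)$. Moreover, pointwise,
\[
\sum_{i\ne l}Q_i^pQ_l\le Q_*^pb+kQ_*b^p,\qquad \Sigma^{p+1}-\sum_iQ_i^{p+1}\ge(p+1)Q_*^pb-b^{p+1}.
\]
Hence
\begin{equation}\label{eq:attr}
J(\Sigma)-kJ_0\le-\frac12I+C\int Q_*b^p.
\end{equation}

We show that the last integral is $o(I)$. Since $b$ is at most $k$ times the second largest $Q_i$,
\[
Q_*b^p\le C\sum_{i\ne l}(Q_iQ_l)^{(p+1)/2}=C'\sum_{i\ne l}\bigl([y,z^i][y,z^l]\bigr)^{-a-1}.
\]
For $0<\tau<1$ write $\tau z^i+(1-\tau)z^l=m_\tau z_\tau$ with $z_\tau\in\Hn$. Then $m_\tau^2\ge\max\{1,2\tau(1-\tau)\cosh\varrho\}$. We use the beta integral
\[
(XY)^{-a-1}=C\int_0^1(\tau(1-\tau))^a\,(\tau X+(1-\tau)Y)^{-2a-2}\,d\tau.
\]
As $\int[y,z_\tau]^{-2a-2}dy$ is a finite constant, we obtain
\[
\int\bigl([y,z^i][y,z^l]\bigr)^{-a-1}dy\le C\int_0^1(\tau(1-\tau))^a\,m_\tau^{-2a-1}\,d\tau\le C(\cosh\varrho)^{-a-1/2}=o(I).
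\]
So \eqref{eq:attr} gives $J(\Sigma)\le kJ_0-I/4$ for large $\varrho$.

Finally, $|J'(\Sigma)|=\Sigma^p-\sum_iQ_i^p\le CQ_*^{p-1}b$, and $Q_*^{p-2}b\le Cb^{\min(1,p-1)}$. Therefore
\[
\|J'(\Sigma)\|_{-1}^2\le C\int Q_*^{2p-2}b^2\le CI\sup b^{\min(1,p-1)}=o(I).\qedhere
\]
\end{proof}

Part (a) of the next proposition is the usual decomposition of Palais--Smale sequences; compare \cite{BS}. Part (b) is the one-sided \L ojasiewicz inequality. The corresponding bound on $kJ_0-J(W)$ is false for $k\ge2$, by Lemma \ref{lem:inter}.

\begin{prop}\label{prop:Loj}
(a) If $W_j$ is bounded in $H^1$ and $\|J'(W_j)\|_{-1}\to0$, then every limit point of $J(W_j)$ is of the form $kJ_0$ with an integer $k\ge0$.

(b) For every $M>0$ and every integer $k\ge0$ there is $C$ such that
\begin{equation}\label{eq:Loj}
J(W)-kJ_0\le C\|J'(W)\|_{-1}^2\qquad\text{whenever}\quad\|W\|_1\le M,\quad J(W)\le(k+\tfrac12)J_0.
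\end{equation}
\end{prop}

\begin{proof}
Let $W_j$ be as in (a). We prove that there are a subsequence, an integer $k\ge0$ and a constant $C$ such that
\begin{equation}\label{eq:seq}
J(W_j)\to kJ_0,\qquad J(W_j)-kJ_0\le C\|J'(W_j)\|_{-1}^2.
\end{equation}
This gives (a). It also gives (b). Otherwise there would be $W_j$ with $\|W_j\|_1\le M$ and $j\|J'(W_j)\|_{-1}^2<J(W_j)-kJ_0\le J_0/2$, in contradiction with \eqref{eq:seq}. Below we pass to subsequences freely.

\emph{Step 1. Decomposition.} For any isometries $\iota_j$, a weak limit of $W_j\circ\iota_j$ is a critical point of $J$. By Lemma \ref{lem:class} it is $0$ or some $Q_z$. In the second case we call $\iota_j(z)$ a sequence of centers. If $z_j^1,\dots,z_j^k$ are sequences of centers whose mutual distances tend to infinity, then the $Q_{z_j^i}$ are asymptotically orthogonal, and $\liminf\|W_j\|_1^2\ge k\|Q\|_1^2$. So we can choose such a family which cannot be enlarged along any subsequence. Put
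\[
\Sigma_j=\sum_{i=1}^kQ_{z_j^i},\qquad\phi_j=W_j-\Sigma_j.
\]
By maximality, $\phi_j\circ\iota_j\rightharpoonup0$ for every sequence of isometries. By Rellich's theorem, $\|\phi_j\|_{L^{p+1}(B)}\to0$ uniformly over unit balls $B$. A covering by unit balls with bounded overlap gives
\[
\int|\phi_j|^{p+1}\le C\sup_B\|\phi_j\|_{L^{p+1}(B)}^{p-1}\,\|\phi_j\|_1^2\to0.
\]
Now
\begin{equation}\label{eq:phi}
L\phi_j=J'(W_j)-J'(\Sigma_j)+F(\Sigma_j+\phi_j)-F(\Sigma_j).
\end{equation}
By Lemma \ref{lem:inter} the right side tends to $0$ in $H^{-1}$; for $k\le1$ we simply have $J'(\Sigma_j)=0$ and $J(\Sigma_j)=kJ_0$. Hence $\|\phi_j\|_1\to0$ and $J(W_j)\to kJ_0$.

\emph{Step 2. Estimate of the remainder.} Replace the centers by points which minimize $\|W_j-\sum_iQ_{z^i}\|_1$ under the constraints $\dist(z^i,z_j^i)\le1$. The minimum tends to zero. Taking weak limits around each center, we see that the centers move by $o(1)$. So the constraints are inactive, and the new $\phi_j$ is orthogonal, for the scalar product of $\|\cdot\|_1$, to the tangent space of $\{Q_z\}$ at each $z_j^i$. We claim that
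\begin{equation}\label{eq:rem}
\|\phi_j\|_1\le C\bigl(\|J'(W_j)\|_{-1}+\|J'(\Sigma_j)\|_{-1}\bigr).
\end{equation}
If not, the bracket is $o(\|\phi_j\|_1)$ along a subsequence. Put $\psi_j=\phi_j/\|\phi_j\|_1$. The difference $F(\Sigma_j+\phi_j)-F(\Sigma_j)-p\Sigma_j^{p-1}\phi_j$ is $O(|\phi_j|^p)$ if $p\le2$, and $O(|\phi_j|^p+\Sigma_j^{p-2}\phi_j^2)$ if $p>2$. Hence \eqref{eq:phi} gives
\[
L\psi_j-p\Sigma_j^{p-1}\psi_j\to0\quad\text{in }H^{-1}.
\]
Around each center, a weak limit of $\psi_j$ solves $L\psi=pQ^{p-1}\psi$ and is orthogonal to the tangent space. By Lemma \ref{lem:ker} it vanishes. Since $\Sigma_j$ is uniformly small outside $k$ large balls, Rellich's theorem gives $1=\|\psi_j\|_1^2=p\int\Sigma_j^{p-1}\psi_j^2+o(1)\to0$. This contradiction proves \eqref{eq:rem}.

\emph{Step 3. Conclusion.} The second derivative of $J$ is bounded on bounded sets. By Taylor's formula and \eqref{eq:rem},
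\[
J(W_j)\le J(\Sigma_j)+C\|J'(\Sigma_j)\|_{-1}^2+C\|J'(W_j)\|_{-1}^2.
\]
By Lemma \ref{lem:inter}, the sum of the first two terms is at most $kJ_0$ for large $j$. This proves \eqref{eq:seq}.
\end{proof}

\section{Similarity solution $W_P$ and Lyapunov functional $\cG_P$}

We call $P_0\in\Gamma$ \emph{exposed} if $\overline{K(P_0)}\setminus\{P_0\}\subset\Omega$. We shall see in Section 4 that every point of $\Gamma$ is exposed. In this section we fix an exposed point $P_0$.

The scaling $u\mapsto\la^au(\la\,\cdot)$ multiplies $D$ by $\la$ and $V$ by $\la^2$. After a translation and a scaling we may therefore assume that $P_0=0$, that the data are given before the time $-3$, and that
\[
|D(x)|+|V(x)|\le\delta\qquad\text{for }|x|\le4.
\]
The number $\delta>0$ will be chosen depending only on $n$ and $p$. Since $P_0$ is exposed, there is $r_0\in(0,\frac12)$ such that
\[
\mathcal S=\{-2\le t\le-1,\ |x|\le2r_0-t\}\subset\Omega.
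\]
Let $\chi(t)$ be smooth, with $0\le\chi\le1$, $\chi=0$ for $t\le-2$ and $\chi=1$ for $t\ge-1$. Then $\tilde u=\chi u$, extended by zero to all $t\le-2$, solves
\[
\Box\tilde u+D\tilde u_t+V\tilde u=|\tilde u|^p+h,\qquad h=2\chi'u_t+(\chi''+D\chi')u+(\chi-\chi^p)|u|^p.
\]
The function $h$ is supported in $\{-2\le t\le-1\}$, and $h\in L^2(\mathcal S)$.

For any vertex $P$ with $|P|<r_0$, not necessarily in $\overline\Omega$, put
\[
W_P(s,y)=e^{-as}\,\tilde u\bigl(P+e^{-s}(-y_0,y')\bigr),\qquad\theta=e^{-s}y_0=t_P-t.
\]
This is defined for $s<S(P)$, where $S(P)$ is the supremum of those $s$ for which the compact set
\begin{equation}\label{eq:trunc}
\Bigl\{(t,x):\ t\ge-2,\ \ t_P-t\ge\sqrt{e^{-2s}+|x-x_P|^2}\Bigr\}
\end{equation}
lies in $\Omega$. If $P\in\overline\Omega$, then $S(P)=\infty$. The function $W_P$ vanishes where $\theta\ge3$, and in particular for $s\le-2$. Since $\Omega$ is relatively open and translations are continuous in $H^1$, we have the following property:
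\begin{equation}\label{eq:cont}
\text{if }s_1<S(P)\text{ and }P'\to P,\text{ then }S(P')>s_1\text{ eventually and }W_{P'}\to W_P\text{ in }H^1((-2,s_1)\times\Hn).
\end{equation}

By \eqref{eq:conj}, $W=W_P$ solves
\begin{equation}\label{eq:W}
W_{ss}+\alpha W_s+LW=F(W)+R,\qquad R=R_0+R_1,
\end{equation}
where $R_0=e^{-(a+2)s}h$ and $R_1=-e^{-(a+2)s}(D\tilde u_t+V\tilde u)$. We have $dt\,dx=e^{-(n+1)s}ds\,dy$ and $\partial_t=e^s(\cosh r\,\partial_s+\sinh r\,\partial_r)$. Consequently
\begin{equation}\label{eq:R}
\int e^{(\alpha+2)s}\|R_0\|^2\,ds\le\|h\|_{L^2(\mathcal S)}^2,\qquad|R_1|\le C\delta\,\theta\,(|W_s|+|\nabla W|+|W|).
\end{equation}
On compact subintervals of $(-\infty,S(P))$, the function $W$ has compact support and the right side of \eqref{eq:W} is in $L^2$. By the linear theory, $W\in C(H^1)\cap C^1(L^2)$ and the usual multiplier identities hold. From now on constants may depend on $u$, but not on $P$.

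\subsection{Uniform bounds for $W_P$}

The damping term in $R_1$ is small, but it does not decay in $s$ near the boundary of the cone. We control it with the weight $\varphi=\theta^\nu$, where $0\le\nu\le1$. This weight satisfies $\varphi_s=-\nu\varphi$ and $|\nabla\varphi|\le\nu\varphi$. Let $e(W)=|\nabla W|^2+\ell W^2$ and
\begin{gather*}
E_\nu=\int\varphi\Bigl(\tfrac12W_s^2+\tfrac12e(W)-G(W)\Bigr),\qquad Y_\nu=\int\varphi\Bigl(WW_s+\tfrac\alpha2W^2\Bigr),\\
\cN_\nu^2=\int\varphi\,\bigl(W_s^2+|\nabla W|^2+W^2\bigr).
\end{gather*}
Multiplying \eqref{eq:W} by $\varphi W_s$ and by $\varphi W$, we get
\begin{align}
E_\nu'&=-\nu E_\nu+\int\varphi\,(-\alpha W_s^2+RW_s)-\int W_s\,\nabla\varphi\cdot\nabla W,\label{eq:E}\\
Y_\nu'&=-\nu Y_\nu+\int\varphi\,\bigl(W_s^2-e(W)+(p+1)G(W)+RW\bigr)-\int W\,\nabla\varphi\cdot\nabla W.\label{eq:Y}
\end{align}

\begin{prop}\label{prop:bound}
There are $M,\sigma>0$ such that, for all $P\in\overline\Omega$ with $|P|<r_0$,
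\[
\sup_s\cN_0(s)\le M,\qquad\int e^{\sigma s}\|R\|^2\,ds\le M.
\]
\end{prop}

\begin{proof}
\emph{Step 1. A weighted inequality.} Let $\nu>0$ and $\cF=E_\nu-\frac\nu{p+1}Y_\nu$. In $\cF'$ the terms containing $G$ cancel, and we are left with
\[
\cF'\le-\alpha\int\varphi W_s^2-\nu\Bigl(\frac12-\frac1{p+1}\Bigr)\int\varphi\,e(W)+\nu\int\varphi|W_s||\nabla W|+C\nu^2\cN_\nu^2+C\cN_\nu\|\varphi^{1/2}R\|.
\]
Applying $L\ge\alpha^2/4$ to $\varphi^{1/2}W$ shows that $\int\varphi\,e(W)\ge c\int\varphi(|\nabla W|^2+W^2)$ for small $\nu$. The third term on the right is at most $\frac\alpha2\int\varphi W_s^2+C\nu^2\cN_\nu^2$, and $\|\varphi^{1/2}R_1\|\le C\delta\cN_\nu$. We fix $\nu$ small, and then take $\delta$ small. This gives
\begin{equation}\label{eq:F}
\cF'\le-c\,\cN_\nu^2+C\|R_0\|^2.
\end{equation}
Since $\theta\le3$ on the support of $W$, we also have
\begin{equation}\label{eq:RN}
\|R\|^2\le2\|R_0\|^2+C\cN_\nu^2.
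\end{equation}

\emph{Step 2. Vertices in $\Omega$.} Let $P\in\Omega$. Then $\Box\tilde u$ is square integrable in the whole cone below $P$. As in \eqref{eq:R}, this implies that $F(W)+R\in L^2(\R;L^2)$. The linear equation $W_{ss}+\alpha W_s+LW=0$ is exponentially stable, so $\cN_0(s)\to0$ as $s\to\infty$. We use only this qualitative fact. Integrating \eqref{eq:F} over $(-2,\infty)$ now gives
\begin{equation}\label{eq:int}
\int\cN_\nu^2\,ds+\int\|R\|^2\,ds\le C.
\end{equation}
By \eqref{eq:E} without weight, $E_0'\le C\|R\|^2$, so $E_0\le C$. By \eqref{eq:Y} without weight,
\begin{equation}\label{eq:vir}
Y_0'=\frac{p+3}2\|W_s\|^2+\frac{p-1}2\|W\|_1^2-(p+1)E_0+\langle R,W\rangle\ge c\,\cN_0^2-C-C\|R\|^2.
\end{equation}
In particular $Y_0'\ge c|Y_0|-C-C\|R\|^2$. Integrating $(e^{-cs}Y_0)'$ from $s$ to $\infty$ bounds $Y_0$ from above. Integrating $(e^{cs}Y_0)'$ from $-2$ to $s$ bounds it from below. Returning to \eqref{eq:vir}, we find $\int_s^{s+1}\cN_0^2\le C$ for all $s$.

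By the trace theorem on $(s,s+1)\times\Hn$, the function $W(s)$ is bounded in $L^2\cap L^{2n/(n-1)}$. H\"older's and Sobolev's inequalities then give
\[
\int|W|^{p+1}\le C\bigl(1+\|W\|_1^{\beta_0}\bigr)
\]
for any nonnegative $\beta_0>(n-1)(p+1)-2n$. By \eqref{eq:ass} we can take $\beta_0<2$. Together with $E_0\le C$, this proves that $\cN_0\le M$.

\emph{Step 3. All vertices.} A point $P\in\Gamma$ is the limit of the points $P-(1/j,0)\in\Omega$. By \eqref{eq:cont}, the bounds $\cN_0\le M$ and \eqref{eq:int} hold for it as well. For any $P\in\overline\Omega$ we now have
\[
\int\varphi|W|^{p+1}\le\|W\|_{L^{p+1}}^{p-1}\|\varphi^{1/2}W\|_{L^{p+1}}^2\le C\cN_\nu^2,
\]
and so $|\cF|\le C\cN_\nu^2$. By \eqref{eq:int}, $\cF$ tends to zero along a sequence. Hence \eqref{eq:F} and \eqref{eq:R} give $\cF(s)\ge-Ce^{-2s}$. For small $\sigma\in(0,2)$,
\[
(e^{\sigma s}\cF)'\le e^{\sigma s}\Bigl(-\frac c2\cN_\nu^2+C\|R_0\|^2\Bigr).
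\]
Integrating, we get $\int e^{\sigma s}\cN_\nu^2\,ds\le C$. We conclude by \eqref{eq:RN}.
\end{proof}

\subsection{Asymptotics of $W_P$}

Let $P\in\overline\Omega$ with $|P|<r_0$, and put
\[
A=J'(W),\qquad Z^2=\|W_s\|^2+\|A\|_{-1}^2,\qquad B=\langle A,L^{-1}W_s\rangle.
\]
Since $W_{ss}=-A-\alpha W_s+R$,
\[
B'=\|W_s\|^2-\langle F'(W)W_s,L^{-1}W_s\rangle+\langle A,L^{-1}(-A-\alpha W_s+R)\rangle.
\]
H\"older's and Sobolev's inequalities give $\||W|^{p-1}\psi\|\le C\|W\|_1^{p-1}\|\psi\|_{H^2}$, and $L^{-1}$ maps $L^2$ to $H^2$. This justifies the formula, by mollification in $s$, and shows that
\[
B'\le-\tfrac12\|A\|_{-1}^2+C\|W_s\|^2+C\|R\|^2.
\]
Also $E_0'\le-\frac\alpha2\|W_s\|^2+C\|R\|^2$. We may thus fix $\eta$ small and $C_1$ large so that
\[
\cG_P(s)=E_0(s)+\eta B(s)+C_1\int_s^\infty\|R\|^2
\]
satisfies
\begin{equation}\label{eq:G}
\cG_P'\le-cZ^2,\qquad|\cG_P-J(W)|\le CZ^2+Ce^{-\sigma s}.
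\end{equation}

\begin{prop}\label{prop:conv}
Let $P\in\overline\Omega$ with $|P|<r_0$. There is $W_P^\infty\in\{0\}\cup\{Q_z:z\in\Hn\}$ such that $\cG_P(s)\downarrow J(W_P^\infty)$. If $s_1\ge0$ and $\cG_P(s_1)\le J(W_P^\infty)+J_0/4$, then
\begin{equation}\label{eq:rate}
\int_s^\infty\bigl(\|W_P-W_P^\infty\|_1^2+\|\partial_sW_P\|^2\bigr)\le Ce^{-2\mu(s-s_1)},\qquad s\ge s_1.
\end{equation}
The constants $C,\mu>0$ do not depend on $P$ or $s_1$.
\end{prop}

\begin{proof}
The function $\cG_P$ is bounded and nonincreasing, so $\int Z^2\,ds<\infty$. Choose $s_j\to\infty$ with $Z(s_j)\to0$. By \eqref{eq:G} and Proposition \ref{prop:Loj}(a), the limit of $\cG_P$ is $kJ_0$ for an integer $k\ge0$, which is bounded in terms of $M$. Put $\mathcal D=\cG_P-kJ_0\ge0$, and let $s_1\ge0$ satisfy $\mathcal D(s_1)\le J_0/4$. We claim that
\[
\mathcal D\le CZ^2+Ce^{-\sigma s}\qquad\text{for }s\ge s_1.
\]
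If $J(W)\le(k+\frac12)J_0$, this follows from \eqref{eq:Loj} and \eqref{eq:G}. Otherwise $\mathcal D\le J_0/4\le J(W)-\cG_P$, and it follows from \eqref{eq:G}.

Therefore $\mathcal D'\le-c\mathcal D+Ce^{-\sigma s}$, and for some $\mu>0$,
\[
\int_s^\infty Z^2\le C\mathcal D(s)\le Ce^{-2\mu(s-s_1)}.
\]
Summing over unit intervals gives $\int_s^\infty\|W_s\|\le Ce^{-\mu(s-s_1)}$. Hence $W(s)$ converges in $L^2$, at this rate, to some $W^\infty\in H^1$. By interpolation with the $H^1$ bound, it converges exponentially in $L^{p+1}$. So $F(W)\to F(W^\infty)$ exponentially in $H^{-1}$.

Passing to the limit in $LW=A+F(W)$ along $s_j$, we see that $J'(W^\infty)=0$ and that $W(s_j)\to W^\infty$ in $H^1$. Thus $J(W^\infty)=kJ_0$, and Lemma \ref{lem:class} shows that $W^\infty$ is $0$ or some $Q_z$. In particular $k\le1$. Finally,
\[
\|W-W^\infty\|_1\le Z+\|F(W)-F(W^\infty)\|_{-1},
\]
which gives \eqref{eq:rate} with a smaller $\mu$.
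\end{proof}

\begin{lem}\label{lem:nonzero}
If $P\in\Gamma$ and $|P|<r_0$, then $W_P^\infty\ne0$.
\end{lem}

\begin{proof}
We first show that small solutions stay small, for any vertex in $\{|P|<r_0\}$. By \eqref{eq:E} and \eqref{eq:Y},
\[
(E_0+\eta_1Y_0)'=-(\alpha-\eta_1)\|W_s\|^2-\eta_1\|W\|_1^2+\eta_1(p+1)\int G(W)+\langle R,W_s+\eta_1W\rangle.
\]
Recall that $\|R_1\|\le C\delta\cN_0$. If $\eta_1$, and then $\eta_2$ and $\delta$, are small in terms of $n$ and $p$, then
\[
E_0+\eta_1Y_0\simeq\cN_0^2\quad\text{and}\quad(E_0+\eta_1Y_0)'\le C\|R_0\|^2\qquad\text{as long as }\cN_0\le\eta_2.
\]
By \eqref{eq:R} and continuity, there are $\eta_3>0$ and $s_2$ with the following property. If $\cN_0<\eta_3$ at some time $s\ge s_2$, then $\cN_0\le\eta_2$ at all later times at which $W$ is defined.

Suppose that $W_P^\infty=0$. By \eqref{eq:rate}, there is $s_3\ge s_2$ such that $\int_{s_3}^{s_3+1}\cN_0^2<\eta_3^2$ for the vertex $P$. By \eqref{eq:cont}, the same holds for $P'=P+(\tau,0)$ if $\tau>0$ is small. Hence $W_{P'}$ is bounded in $H^1\times L^2$ for $s<S(P')$.

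The point $P\notin\Omega$ lies inside the cone below $P'$, so $S(P')<\infty$. Therefore the hyperboloid which bounds \eqref{eq:trunc}, for the vertex $P'$ and $s=S(P')$, contains a point $P''\notin\Omega$. Since $\mathcal S\subset\Omega$, we have $t_{P''}>-1$. Near $P''$, the region below the hyperboloid lies in $\Omega$, and $u=\tilde u$ is in $H^1$ of that region. The hyperboloid is strictly space-like. So Lemma \ref{lem:cont} gives $P''\in\Omega$, a contradiction.
\end{proof}

\section{The proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:main}]
In Steps 1--3 we prove (i) and (ii) near an exposed point $P_0$, normalized as in Section 3. In Step 4 we show that all points are exposed. For $P=(T(X),X)$ with $|P|<r_0$, Lemma \ref{lem:nonzero} gives $W_P^\infty=Q_{z(X)}$ for some $z(X)\in\Hn$. Let $d(X)$ correspond to $z(X)$ as in \eqref{eq:QU}.

\emph{Step 1. Uniform convergence.} Choose $s_1\ge1$ so large that $\cG_{P_0}(s_1-1)\le\frac98J_0$, and that $C_1\int_{s_1-1}^\infty\|R\|^2\le\frac1{16}J_0$ for all $P\in\Gamma$ with $|P|<r_0$. By monotonicity,
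\[
\cG_P(s_1)\le\int_{s_1-1}^{s_1}(E_0+\eta B)\,ds+\tfrac1{16}J_0.
\]
The quantity $E_0+\eta B$ is a Lipschitz function of $(W,W_s)$ on bounded subsets of $H^1\times L^2$. By \eqref{eq:cont}, the integral converges as $P\to P_0$ to its value at $P_0$, which is at most $\frac98J_0$. Hence $\cG_P(s_1)\le\frac54J_0$ for all $P\in\Gamma$ near $P_0$. For these $P$, the estimate \eqref{eq:rate} holds with the same $s_1$.

In particular, $X\mapsto Q_{z(X)}\in L^2$ is the uniform limit of the continuous maps $X\mapsto\int_s^{s+1}W_P$. Since $Q_z\rightharpoonup0$ as $z\to\infty$, the points $z(X)$ stay in a compact set for $X$ near $0$. Thus $|d(X)|\le c<1$ there.

In the coordinates of \eqref{eq:conj}, we have $u_{X,\la}=e^{as}W_P(s-\log\la,y)$ wherever $\chi=1$. So \eqref{eq:rate} and \eqref{eq:QU} give, for $X$ near $0$ and small $\la$,
\begin{equation}\label{eq:cone}
\|u_{X,\la}-U_{d(X)}\|_{H^1(\mathcal K)}\le C_{\mathcal K}\la^\mu\qquad\text{for every open set }\mathcal K\Subset\{|x|<-t\}.
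\end{equation}

\emph{Step 2. Regularity of $T$.} Let $X\ne\tilde X$ be near $0$, and put $d=d(X)$, $\tilde d=d(\tilde X)$ and
\[
\la=|\tilde X-X|,\qquad\zeta=\frac{\tilde X-X}\la,\qquad\tau=\frac{T(\tilde X)-T(X)}\la\in[-1,1].
\]
Then
\begin{equation}\label{eq:shift}
u_{X,\la}(t,x)=u_{\tilde X,\la}(t-\tau,x-\zeta).
\end{equation}
Let $\mathcal B$ be the ball of radius $\frac12$ around $(-4,0)$. Both $\mathcal B$ and $\mathcal B-(\tau,\zeta)$ lie in a fixed compact subset of $\{|x|<-t\}$. Applying \eqref{eq:cone} at $X$ and at $\tilde X$, we get
\[
\|U_d-U_{\tilde d}(\cdot-(\tau,\zeta))\|_{L^2(\mathcal B)}\le C\la^\mu.
\]
On $\mathcal B$ both functions lie between positive constants. So their powers of order $-1/a$ also differ by $O(\la^\mu)$ in $L^2(\mathcal B)$. Up to the common factor $\kappa^{-1/a}$, these powers are the affine functions
\[
\frac{d\cdot x-t}{\sqrt{1-|d|^2}}\qquad\text{and}\qquad\frac{\tilde d\cdot(x-\zeta)-t+\tau}{\sqrt{1-|\tilde d|^2}}.
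\]
Comparing coefficients, we find $|d-\tilde d|+|\tau-\tilde d\cdot\zeta|\le C\la^\mu$. That is,
\[
|d(X)-d(\tilde X)|\le C|\tilde X-X|^\mu,\qquad|T(\tilde X)-T(X)-d(X)\cdot(\tilde X-X)|\le C|\tilde X-X|^{1+\mu}.
\]
Hence $T$ is $C^{1,\mu}$ near $0$, with $\nabla T=d$ and $|\nabla T|<1$.

\emph{Step 3. The profile outside the cone.} Let $d=d(X)$, and let $(t_1,\zeta)$ be a point of the set in \eqref{eq:profile}. Put $\tilde X=X+\la\zeta$ and $\tau=(T(\tilde X)-T(X))/\la$, so that \eqref{eq:shift} holds. By Step 2, $\tau=d\cdot\zeta+O(\la^\mu)$ and $d(\tilde X)=d+O(\la^\mu)$. For small $\la$, the ball of radius $1/(4\Lambda)$ around $(t_1-\tau,0)$ lies in a fixed compact subset of $\{|x|<-t\}$. Using \eqref{eq:cone} at $\tilde X$, we obtain $\|u_{X,\la}-U_d\|_{H^1}\le C\la^\mu$ on the ball of that radius around $(t_1,\zeta)$. A bounded number of such balls covers the set in \eqref{eq:profile}.

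\emph{Step 4. All points are exposed.} Call $(T(X),X)$ \emph{good} if $T$ is $C^1$ with $|\nabla T|<1$ in a neighborhood of $X$. The other points of $\Gamma$, which we call \emph{bad}, form a closed set. By Step 2, exposed points are good.

Let $P\in\Gamma$ be a point which is not exposed. Then $\overline{K(P)}$ contains another point $P'\in\Gamma$, and $T(x_P)-T(x_{P'})\ge|x_P-x_{P'}|>0$. Since $T$ is $1$-Lipschitz, it increases with slope one along the segment from $x_{P'}$ to $x_P$. So $P'$ is bad, and $t_{P'}<t_P$.

Suppose that there is a bad point $P_1$. Among the bad points of the compact set $\overline{K(P_1)}$, choose a point $P$ with the least time coordinate. It is not exposed. By the last paragraph there is an earlier bad point in $\overline{K(P)}\subset\overline{K(P_1)}$, a contradiction. So there are no bad points, and by the same paragraph every point is exposed. Steps 1--3 now apply near every point of $\Gamma$, and a finite covering completes the proof.
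\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:point}]
Here $H^1(B_1)$ embeds compactly into $L^{2p}(B_1)$, and the lower order and nonlinear terms are locally Lipschitz from $H^1\times L^2$ to $L^2$. Hence $H^2\times H^1$ regularity propagates in $\Omega$; this is \cite[Proposition 4.3.9]{CH}, applied in small cones. So $v=u_t$ has locally finite energy and solves
\[
\Box v+Dv_t+Vv=F'(u)v.
\]
Let $X$ range over a compact set, and write $u_\la=u_{X,\la}$, $d=\nabla T(X)$ and $\partial=(\partial_t,\nabla)$.

Since $|d|\le c<1$, the estimate \eqref{eq:profile} bounds $u_\la$ in $H^1$ of a fixed neighborhood of $\{-1\}\times\overline{B_1}$. It therefore bounds it in $L^q$ there, where $q=\frac{2(n+1)}{n-1}$. Given a small $\rho>0$, there is a time in $(-1-\rho/2,-1)$ at which $\rho\int(|\partial u_\la|^2+|u_\la|^q)\,dx\le C$, with $C$ independent of $\rho$ and $\la$. Fix $\rho$ so small that, by \eqref{eq:scale}, Proposition \ref{prop:local}(b) applies at this time to all balls of radius $\rho$ with center in $\overline{B_1}$. It gives
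\[
\|u_\la(-1)\|_{H^1(B_1)}+\|\partial_tu_\la(-1)\|_{L^2(B_1)}\le C.
\]

Let $m(\la)=\|\partial\partial_tu_\la(-1)\|_{L^2(B_1)}$. By the last bound and the compact embedding, for small $\la$,
\[
\|\Box\partial_tu_\la(-1)\|_{L^2(B_1)}\le C\la\,m(\la)+C\|\partial_tu_\la(-1)\|_{L^{2p}(B_1)}\le\tfrac12m(\la)+C.
\]
Now $m(\la)=\la^{a+2-n/2}\|\partial v(T(X)-\la)\|_{L^2(B(X,\la))}$, and $a+2-\frac n2>\frac32$. So the energy inequality for $v$ in the cone below $(T(X),X)$ gives
\[
-\la\frac{dm}{d\la}\le-m+C
\]
in the sense of distributions. Hence $m$ stays bounded as $\la\to0$, uniformly in $X$. By the equation and interior elliptic regularity, $u_\la(-1)$ is bounded in $H^2(B_{1/2})$. By \eqref{eq:profile} and the trace theorem,
\begin{equation}\label{eq:slice}
\|u_\la(-1)-U_d(-1)\|_{L^2(B_1)}\le C\la^\mu.
\end{equation}
Since $n\le3$, interpolation between these two bounds gives $|u_\la(-1,0)-U_d(-1,0)|\le C\la^{\mu/4}$. This is the assertion.
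\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:crit}]
We have $p_S(n)\le\frac{n+1}{n-2}$ for $3\le n\le9$, so \eqref{eq:extra} holds in all cases. If the data are supported in $B_R$, then $T(x)\ge|x|-R$ and $u=0$ for $|x|>t+R$. Thus, for $t<\inf T$, the function $u$ is an energy solution with this support. By \cite[Theorem 1.1]{ITW}, under the present assumptions the time of existence of such a solution is finite, and at most $\exp(C\eps^{-p(p-1)})$ for small $\eps$. Hence $T$ is finite and attains its minimum. At a minimum point $\nabla T=0$. The last claim is \eqref{eq:slice}, which used only \eqref{eq:profile}.
\end{proof}

\appendix

\section{Local existence and finite propagation speed}\label{sec:app}

Let $q=\frac{2(n+1)}{n-1}$ and $\cP=\Box+D\partial_t+V$. We speak of case II if $n\ge6$ and $p>\frac{n+1}{n-2}$, and of case I otherwise.

\begin{prop}\label{prop:local}
(a) Two solutions in a cone with the same Cauchy data on its base coincide.

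(b) There is $\eps_0=\eps_0(n,p)>0$ with the following property. Suppose that the norm of $(f,g)$ in $H^1(B_1)\times L^2(B_1)$ and the norms of $D,V$ in $L^\infty(B_1)$ are at most $\eps_0$. In case II, suppose also that $(f,g)\in H^{3/2}(B_1)\times H^{1/2}(B_1)$ and that the norms of $D,V$ in $W^{1,\infty}(B_1)$ are at most $\eps_0$. Then there is a solution in $\{0\le t<1-|x|\}$. In case I its $H^1\times L^2$ norm on each time slice is at most $1$.
\end{prop}

\begin{proof}
We extend the data and the coefficients to $\R^n$, with support in $B_2$ and comparable norms, and work on $[0,1]\times\R^n$. The Strichartz estimates \cite{LS} give, in cases I and II respectively,
\begin{align}
\|w\|_{L^{2p}}+\|(w,w_t)\|_{L^\infty(H^1\times L^2)}&\le C\bigl(\|(w,w_t)(0)\|_{H^1\times L^2}+\|\Box w\|_{L^1L^2}\bigr),\label{eq:S1}\\
\|w\|_{L^q}+\|(w,w_t)\|_{L^\infty(H^{1/2}\times H^{-1/2})}&\le C\bigl(\|(w,w_t)(0)\|_{H^{1/2}\times H^{-1/2}}+\|\Box w\|_{L^{q'}+L^1H^{-1/2}}\bigr).\label{eq:S2}
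\end{align}
In \eqref{eq:S1} we use that $2p\le\frac{2(n+1)}{n-2}$ if $n\ge3$. Lipschitz functions are multipliers on $H^{\pm1/2}$. So for small $\eps_0$ both estimates hold with $\cP$ in place of $\Box$.

Let $(r_1,r_2)=(2p,2)$ in case I, and $(r_1,r_2)=(q,q')$ in case II. Then $pr_2\le r_1$, so on bounded sets
\begin{equation}\label{eq:lip}
\|F(u)-F(w)\|_{L^{r_2}}\le C\bigl(\|u\|_{L^{r_1}}+\|w\|_{L^{r_1}}\bigr)^{p-1}\|u-w\|_{L^{r_1}}.
\end{equation}
Hence the iteration $\cP u_{j+1}=F(u_j)$, $u_0=0$, converges to a small solution. This proves (b) in case I.

In case II, let $\|\cdot\|_{\mathcal X}$ denote the left side of \eqref{eq:S2}. For any first order derivative $\partial$,
\[
\cP\,\partial u_{j+1}=F'(u_j)\,\partial u_j-(\partial D)\,\partial_tu_{j+1}-(\partial V)\,u_{j+1}.
\]
The Cauchy data of $\partial u_{j+1}$ are bounded in $H^{1/2}\times H^{-1/2}$, because $F(f)\in L^{2n/(n+1)}\subset H^{-1/2}$. So \eqref{eq:S2} and smallness give $\|\partial u_{j+1}\|_{\mathcal X}\le C_{f,g}+\frac12\|\partial u_j\|_{\mathcal X}$. Thus the limit belongs to $W^{1,q}$ of space-time, which embeds into $L^{2(n+1)/(n-3)}\subset L^{2p}_\loc$. The linear equation for $\partial u$ shows that $(u,u_t)$ is continuous with values in $H^{3/2}\times H^{1/2}$.

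It suffices to prove (a) in small cones. After scaling, the coefficients are small in such a cone $K$. So are the $L^{r_1}(K)$ norms of the two solutions $u$ and $w$, because $a>(n+1)/r_1$. By finite propagation speed for $\cP$, the difference $u-w$ agrees in $K$ with the solution of $\cP v=1_K(F(u)-F(w))$ with zero data. The linear estimate and \eqref{eq:lip} then give $u=w$ in $K$.
\end{proof}

Let $u_\la(t,x)=\la^au(t_1+\la t,X+\la x)$ and $\mathfrak e=\la\int_{B(X,\la)}(|\partial u|^2+|u|^q)(t_1,x)\,dx$. A change of variables gives
\begin{equation}\label{eq:scale}
\|(u_\la,\partial_tu_\la)(0)\|_{H^1(B_1)\times L^2(B_1)}\le C\la^{\alpha/2}\bigl(\mathfrak e^{1/2}+\mathfrak e^{1/q}\bigr).
\end{equation}
Taking $t_1=0$ and $\la$ small, we see that $T>0$ everywhere. By Proposition \ref{prop:local}(a), the solutions in different cones fit together. Unless it is infinite, $T$ is $1$-Lipschitz, being a supremum of functions $t_P-|x-x_P|$.

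\begin{lem}\label{lem:cont}
Let $0<c<1$ and $\rho>0$. Suppose that $\mathcal C=\{c|x-x_P|<t_P-t<\rho\}$ is contained in $\Omega$ and that $u\in H^1(\mathcal C)$. Then $P\in\Omega$.
\end{lem}

\begin{proof}
By Sobolev's inequality, $|\partial u|^2+|u|^q$ is integrable on $\mathcal C$. Fix $c'\in(c,1)$. There is a sequence $\tau\to0$ along which $\mathfrak e$ is bounded, where $t_1=t_P-\tau$, $X=x_P$ and $\la=\tau/c'$. By \eqref{eq:scale} and Proposition \ref{prop:local}, for small $\tau$ in this sequence the solution extends to the cone with vertex $(t_1+\la,x_P)$. Since $\la>\tau$, this cone contains $P$.
\end{proof}

\end{document}
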